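\documentclass[reqno,a4paper]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\title{Uniqueness of Blow--Ups at Collapsing Type~I Singularities\\of the Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\RRR}{\mathrm{R}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
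\newcommand{\bg}{\bar g}
\newcommand{\bF}{\bar f}
\newcommand{\bX}{\bar X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove that the blow--up limit is unique at every point of a closed four--dimensional Type~I Ricci flow whose volume tends to zero. Nothing is assumed about the limit soliton. More generally, in dimension four uniqueness can fail only if blow--ups at nearby points produce a round cylinder that outlives the singular time. The same holds in every dimension for solitons that look flat or round cylindrical at infinity. The proof also shows that four--dimensional shrinkers with uniformly bounded curvature and entropy and uniformly positive scalar curvature have finitely many entropy values and diffeomorphism types.
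\end{abstract}

\section{Introduction and Main Results}

Let $(M^n,g(t))$, $t\in[0,T)$, be a Ricci flow on a closed manifold which becomes singular at the finite time $T$. The flow is of \emph{Type~I} if $(T-t)\abs{\Rm}$ is bounded. To study the singularity, one sets
\begin{equation}\label{resc}
s=-\log(T-t),\qquad \wt g(s)=\frac{g(t)}{T-t},\qquad\text{so that}\qquad \partial_s\wt g=-2\Rc_{\wt g}+\wt g .
\end{equation}
We call any solution of the last equation a \emph{rescaled flow}.

\begin{defn}[Blow--up limits and nearby limits]
A \emph{blow--up limit} at $p\in M$ is a pointed Cheeger--Gromov limit of $(M,\wt g(s_j),p)$ with $s_j\to\infty$. A \emph{nearby limit} at $p$ is such a limit of $(M,\wt g(s_j),p_j)$, where $d_{g(t_j)}(p,p_j)\to0$ at the corresponding times $t_j$.
\end{defn}

Naber~\cite{Nab10} and Enders--M\"uller--Topping~\cite{EMT11} showed that every blow--up limit of a Type~I flow is a \emph{shrinker}, that is, a complete manifold $(N,\bg)$ with a function $\bF$ such that $\Rc+\nabla^2\bF=\bg/2$. Mantegazza and M\"uller~\cite{MM15} gave another proof. They evaluate Perelman's functional
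\[
\sW(g,f)=\int\big(\RRR+\abs{\nabla f}^2+f-n\big)(4\pi)^{-n/2}e^{-f}\,dV
\]
on $\wt g(s)$ and the potential $\wt f(s)$ of an adjoint heat kernel based at $(p,T)$. The function $\theta(s)=\sW(\wt g(s),\wt f(s))$ increases to a limit $\Theta(p)$, and they prove that every blow--up limit at $p$ has entropy $\Theta(p)$. They view this as a step towards the open problem of whether noncompact blow--up limits are independent of the sequence $s_j$.

The known uniqueness theorems start from a model of a prescribed kind. Compact shrinkers are treated in~\cite{SW15,Ache12,CMZ24} by Simon's method~\cite{Sim83}. Round cylinders are treated by Colding--Minicozzi~\cite{CM25}, Li--Wang~\cite{LW24}, Fang--Li~\cite{FL} and Bamler--Lai~\cite{BL26}, and cylinders over closed Einstein manifolds by Li~\cite{Li26}. Asymptotically conical shrinkers are treated by Li--Yan--Zhang~\cite{LYZ26}. For collapsing K\"ahler surfaces, the limits are identified by classification~\cite{BCCD24,CCHZ26,XZ26}. Outside the K\"ahler setting, these results leave open the shrinkers that have cylindrical ends without being cylinders. Such shrinkers exist in dimension four and do occur when the volume collapses~\cite{BCCD24}. No classification of them is known.

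Our first result requires no information about the model.

\begin{thm}[Uniqueness for collapsing flows]\label{thmcoll}
Let $(M^4,g(t))$ be a closed Type~I Ricci flow with $\Vol(M,g(t))\to0$ as $t\to T$. Then for every $p\in M$, all blow--up limits at $p$ are isometric.
\end{thm}

The collapsing is used only to rule out one particular kind of nearby limit.

\begin{defn}[Cylinders and round ends]
A \emph{round cylinder} is a complete manifold covered by $S^k(\varrho)\times\RR^{n-k}$, where $2\le k\le n-1$. It is \emph{critical} if $\varrho^2=2(k-1)$ and \emph{wide} if $\varrho^2>2(k-1)$. Flat manifolds are counted as critical cylinders with $k=0$. A shrinker of bounded geometry has \emph{round ends} if each of its pointed limits along a divergent sequence of points is a critical cylinder.
\end{defn}

In the original time variable, a nonflat critical cylinder becomes extinct exactly at the singular time, whereas a wide cylinder is still smooth then.

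\begin{thm}[The alternative in dimension four]\label{thmfour}
Let $(M^4,g(t))$ be a closed Type~I Ricci flow and let $p\in M$. If no nearby limit at $p$ is a wide cylinder, then all blow--up limits at $p$ are isometric.
\end{thm}

Both theorems follow from the next one, and they inherit its rate of convergence.

\begin{thm}[Uniqueness for shrinkers with round ends]\label{thmmain}
Let $(M^n,g(t))$ be a closed Type~I Ricci flow. Suppose that one blow--up limit $(N,\bg,\bF)$ at $p$ has round ends and that no nearby limit at $p$ is a wide cylinder. Then every blow--up limit at $p$ is isometric to $(N,\bg)$. More precisely, there are $c>0$ and embeddings $\psi_s$ into $M$ of domains exhausting $N$, such that for every compact $K\subset N$, every $j$ and all large $s$,
\[
\norm{\psi_s^*\wt g(s)-\bg}_{C^j(K)}+\norm{\psi_s^*\wt f(s)-\bF}_{C^j(K)}\le C_{K,j}\,s^{-c},\qquad 0\le\Theta(p)-\theta(s)\le Cs^{-1-c}.
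\]
\end{thm}

The same argument can be applied to a sequence of shrinkers.

\begin{thm}[Finitely many entropy values]\label{thmfinite}
For every $C_0>0$, the four--dimensional shrinkers with $\abs{\Rm}\le C_0$, $\RRR\ge1/C_0$ and entropy at least $-C_0$ have only finitely many entropy values and diffeomorphism types. The compact ones have uniformly bounded diameter.
\end{thm}

Let us describe the method. The difficulty is already visible on an end that looks like $S^2\times\RR^2$. The radius of the sphere is unstable and can be varied along each ray to infinity. This gives infinitely many unstable directions, so one does not expect the linearized soliton operator to be Fredholm on bounded tensors. On the other hand, the entropy is not defined for unbounded perturbations. We keep bounded tensors and give up the Fredholm property. An a priori estimate and the Hahn--Banach theorem provide a left inverse, which suffices for a {\L}ojasiewicz inequality.

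Two more points are needed to apply this inequality to the flow. First, DeTurck's gauge does not damp the conformal motions of the spheres, so we add a term built from the Ricci tensor of the shrinker. Second, the soliton defect of a time slice need not decay at infinity. We therefore apply the inequality to a tilted slice, which asymptotically follows the soliton vector field.

\begin{rems}\
\begin{enumerate}
\item We do not settle the uniqueness problem in general, even in dimension four. Wide cylinders do occur as nearby limits, for instance at a nondegenerate neckpinch (where uniqueness is known). Theorem~\ref{thmfour} shows that they are the only remaining obstacle for four--dimensional Type~I flows.
\item No integrability, stability or nondegeneracy of the shrinker is assumed.
\item The idea of working in a space of bounded perturbations adapted to the ends comes from Chodosh--Schulze~\cite{CS21}; see also~\cite{LYZ26}. For mean curvature flow in $\RR^3$, shrinkers with conical and cylindrical ends are treated in~\cite{OAI26} without any hypothesis like ours. There each cylindrical end has a single unstable parameter, which is controlled by a Stokes phenomenon. Our local improvement arguments are in the spirit of Brendle~\cite{Bre20} and Bamler--Kleiner~\cite{BK22}.
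\end{enumerate}
\end{rems}

Section~\ref{secpot} collects estimates for the potential, and Section~\ref{seccyl} studies almost cylindrical regions. The {\L}ojasiewicz inequality is proved in Section~\ref{secloj} and applied to the flow in Section~\ref{secgauge}. The theorems are deduced in Section~\ref{secproofs}.

\section{The Potential Functions --- Pointwise Estimates}\label{secpot}

Given a metric $g$ and a function $f$, we write $d\nu=(4\pi)^{-n/2}e^{-f}dV$, $\Div_f=e^f\Div(e^{-f}\,\cdot\,)$, $\Delta_f=\Delta-\nabla_{\nabla f}$ and
\[
\sS=\Rc+\nabla^2f-\tfrac12g,\qquad \sP=\RRR+2\Delta f-\abs{\nabla f}^2+f-n .
\]
Then
\begin{equation}\label{Pid}
\nabla\sP=2\Div_f\sS,\qquad \abs{\nabla f}^2=f-\RRR+2\tr\sS-\sP .
\end{equation}

\begin{defn}[Controlled flows]
A \emph{controlled flow} $(M,g(s),f(s),p)$, $s\ge-1$, is a complete rescaled flow of uniformly bounded geometry with a solution $f$ of $\partial_sf=\abs{\nabla f}^2-\tr\sS$, such that $\nu$ is a probability measure and, with $d=d_{g(s)}(p,\cdot)$,
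\begin{gather}
C^{-1}d^2-C\le f\le Cd^2+C,\qquad \abs{\nabla^jf}\le C_j(1+d)^{C_j},\label{fbounds}\\
\int\Big(\phi-\int\phi\,d\nu\Big)^2d\nu\le2\int\abs{\nabla\phi}^2d\nu\quad\text{for all }\phi.\label{poinc}
\end{gather}
\end{defn}

Here bounded geometry means bounds on all derivatives of the curvature and a positive lower bound on the injectivity radius. For a controlled flow, the entropy $\theta(s)=\sW(g(s),f(s))=\int\sP\,d\nu$ satisfies Perelman's formula $\theta'=2\int\abs{\sS}^2d\nu$.

\begin{lemma}\label{lemcontrolled}
The pair $(\wt g(s),\wt f(s))$ of a closed Type~I flow is controlled for large $s$.
\end{lemma}

\begin{proof}
Bounded geometry follows from~\cite{Shi89,Per02}. The two--sided bound on $f$ is~\cite[Propositions~2.7 and~2.8]{MM15}. The Poincar\'e inequality holds for adjoint heat kernels based at regular times by Hein--Naber~\cite{HN14}, and it passes to their limits.

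A positive solution $u\le u_0$ of the adjoint heat equation on a unit time interval of bounded geometry satisfies $\abs{\nabla\log u}^2\le C(1+\log(u_0/u))$ at the earlier endpoint; see~\cite{Ni06}. Hence $\abs{\nabla f}\le C(1+d)$, and $u=e^{-f}$ varies by a bounded factor on balls of radius $\varrho=(1+d)^{-1}$. For a cutoff function $\chi$ on such a ball, the equation then gives $\abs{\frac{d}{ds}\int\chi u}\le C\varrho^{-2}\int\chi u$. So $u$ varies by a bounded factor on parabolic balls of radius $\varrho$. Interior estimates yield $\abs{\nabla^ju}\le C_j\varrho^{-j}u$.
\end{proof}

\begin{lemma}\label{lempoint}
For a controlled flow, put $\delta(s)^2=\theta(s+1)-\theta(s)$. For all $\eps>0$ and $j\ge0$ there is $C$ such that
\begin{gather}
\abs{\nabla^j\sS}+\abs{\sP-\theta}\le C\delta^{1-\eps}e^{f/2},\label{Spoint}\\
f\le\tfrac14(d+C)^2\quad\text{wherever}\quad\tfrac14(d+C)^2\le2(1-\eps)\log(1/\delta).\label{fsharp}
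\end{gather}
\end{lemma}

\begin{proof}
All space and time derivatives of $\sS$ and $f$ grow polynomially. On a space--time box of size $(1+d)^{-C}$, the function $f$ has bounded oscillation, so the $L^2$ norm of $\sS$ there is at most $C\delta e^{f/2}$. Interpolation gives $\abs{\nabla^j\sS}\le C(\delta e^{f/2})^{1-\eps}(1+d)^C$. By~\eqref{fbounds} this implies~\eqref{Spoint} for $\sS$. By~\eqref{Pid} and~\eqref{poinc} it also implies $\norm{\sP-\theta}_{L^2(\nu)}\le C\delta^{1-\eps}$. Interpolating once more and renaming $\eps$, we get~\eqref{Spoint} for $\sP$.

Where $f\le2(1-\eps)\log(1/\delta)$, the right side of~\eqref{Spoint} is bounded, so $\abs{\nabla f}^2\le f+C$ by~\eqref{Pid}. Thus $2\sqrt{f+C}$ is $1$--Lipschitz there. Integration along geodesics from $p$ gives~\eqref{fsharp}.
\end{proof}

\section{Almost Cylindrical Regions}\label{seccyl}

Let $\sC_k=S^k\times\RR^{n-k}$ carry the critical metric $g_S+dy^2$ and the potential $\abs y^2/4$, where $k\in\{0,2,\dots,n-1\}$ and $\sC_0=\RR^n$. Its rescaled flow is $g_S+e^sdy^2$. Directions tangent to $S^k$ are called \emph{vertical}, and the others \emph{horizontal}. Let $\mathcal O_k$ be the $O(n)$--orbit of its curvature tensor. On any Riemannian manifold, we measure the deviation from a critical cylinder by
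\[
\Lambda=\min_k\dist(\Rm,\mathcal O_k)+\abs{\nabla\Rm}.
\]
Where $\Lambda$ is small, the minimizing $k$ is locally constant. Along a flow, $\nabla\Rm$ solves a homogeneous linear parabolic system. A bound on $\Lambda$ in a backward parabolic neighborhood therefore gives proportional bounds on all $\nabla^j\Rm$, $j\ge1$.

On $\sC_k$, the operator $\Delta_f+2\Rm$ on symmetric two--tensors has discrete spectrum in Gaussian $L^2$. Its eigentensors grow polynomially, and those with $\Div_f=0$ span the orthogonal complement of the Lie derivatives of the metric; see~\cite{CM25}. The term $2\Rm$ acts as the identity on multiples of $g_S$, negatively on vertical trace--free tensors, and as zero on the other components. The first two nonzero eigenvalues of $-\Delta_S$ are
\begin{equation}\label{sphere}
\frac{k}{2(k-1)}>\frac12\qquad\text{and}\qquad\frac{k+1}{k-1}>1 .
\end{equation}
Hence the eigentensors with nonnegative eigenvalue are spanned by three families. Constant horizontal tensors and first spherical harmonics times $g_S$ are Lie derivatives. The remaining ones are $q_j(y)g_S$, where $q_j$ is a Hermite polynomial of degree $j\le2$; they are $\Div_f$--free and have eigenvalue $1-j/2$.

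\begin{lemma}[Linearization]\label{lemlin}
Let $I=(-\infty,0]$ or $I=\RR$, and let $w:I\to(0,\infty)$ be continuous and bounded for $s\le0$. Let $(g_i(s),x_i)$ be complete pointed rescaled flows and let $\eps_i\to0$. Suppose that
\[
\Lambda\le\eps_i\,w(s)\big(1+d_{g_i(s)}(x_i,\cdot)\big)
\]
on parabolic neighborhoods of $(x_i,0)$ which exhaust space and $I$, and that $\log w$ is Lipschitz. After passing to a subsequence, there are $k$ and Hermite polynomials $q_0,q_1,q_2$ (all zero if $k=0$) with
\[
e^{(1-j/2)s}\norm{q_j}\le Cw(s)\quad\text{for all }s\in I,
\]
such that $q=q_0+q_1+q_2$ has the following properties. At time $0$, in suitable charts, $\eps_i^{-1}(\RRR-\frac k2)$ converges to $-k(\frac12+\Delta)q$. If $q=0$, then $\Lambda(x_i,0)=o(\eps_i)$.
\end{lemma}

\begin{proof}
At $(x_i,0)$, choose an orthonormal frame in which $\Rm$ is within $C\eps_i$ of the curvature tensor of $\sC_k$ at a base point $o$. Consider the map $\exp_{x_i}\circ\exp_o^{-1}$ away from a small neighborhood of the cut locus of $o$. By the Jacobi equation, it pulls $g_i(0)$ back to $g_S+dy^2+O(\eps_ie^{C\abs y})$, with similar bounds for all derivatives. This holds on each compact set for large $i$. If $k\ge2$, construct a second such map centered at the antipodal point, using the frame transported along a meridian. The two maps are affine up to errors of the same size, their $1$--jets are $O(\eps_i)$--close at one point, and the overlap of their domains is connected. So they differ by $O(\eps_ie^{C\abs y})$ and can be glued with a cutoff function. We obtain immersions of exhausting domains of $\sC_k$ satisfying the same estimate.

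The endomorphism $\Pi_i=2\Rc_{g_i}$ satisfies $\partial_sg_i=g_i(1-\Pi_i)$ and $\partial_s\Pi_i=\Delta\Pi_i+2\Rm(\Pi_i)-\Pi_i$, and the last expression is $O(\eps_i(1+\abs y))$. By integration, the estimate persists in the same charts at other times, with constants locally bounded in $s$. Hence $\eps_i^{-1}(g_i(s)-g_S-e^sdy^2)$ subconverges smoothly to a solution $h$ of the linearized flow with at most exponential growth in space. In the coordinate $e^{s/2}y$, this equation says that $\partial_sh-(\Delta_f+2\Rm)h$ is a Lie derivative of the metric. So for each $\Div_f$--free eigentensor $\phi$ with eigenvalue $\lambda$,
\[
\scal{h(s),\phi}_{L^2}=e^{\lambda s}\scal{h(0),\phi}_{L^2}.
\]

We may also construct the charts directly at time $s$, from the corresponding frame. This gives a limit $h'$ with $\abs{h'}\le Cw(s)e^{C\abs y}$, where $C$ is independent of $s$. The transition maps are the identity up to $O(\eps_i)$, so $h'-h(s)$ is the Lie derivative of the metric along a vector field of at most exponential growth. Therefore $\abs{\scal{h(s),\phi}}\le C_\phi w(s)$. Letting $s\to-\infty$, we see that the components with $\lambda<0$ vanish. Thus $h(0)=qg_S$ modulo the closure of the Lie derivatives, with the stated bounds on $q_j$.

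The linearizations of $\RRR$, of $\nabla\Rm$, and of the component of $\Rm$ normal to $\mathcal O_k$ are differential operators which annihilate Lie derivatives. The first of them maps $qg_S$ to $-k(\frac12+\Delta)q$. This proves the lemma.
\end{proof}

Write $P_L(x,s)=B_{g(s)}(x,L)\times[s-L,s+L]$, and let $P^-_L(x,s)$ be its past half.

\begin{cor}\label{corhalf}
There are $\eps_0,L_0>0$ such that, if $\Lambda\le\eps_0$ on $P_{L_0}(x,s)$, then
\[
\Lambda(x,s)\le\frac12\sup_{(x',s')\in P_{L_0}(x,s)}\frac{\Lambda(x',s')}{\max\{1,e^{3(s'-s)/4}\}} .
\]
\end{cor}

\begin{proof}
Otherwise, apply Lemma~\ref{lemlin} to a sequence of counterexamples, with $w=\max\{1,e^{3s/4}\}$ and $\eps_i$ equal to the supremum. The polynomial $(\frac12+\Delta)q$ is bounded, so $q=q_0$. Letting $s\to+\infty$ gives $q_0=0$. Hence $\Lambda(x_i,0)=o(\eps_i)$, a contradiction.
\end{proof}

On a normalized shrinker with entropy $\Theta$ we have $\RRR+\abs{\nabla\bF}^2=\bF-\Theta$. We put
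\[
r=2(\bF-\Theta+1)^{1/2},\qquad\bX=\nabla\bF,
\]
and denote the flow of $\bX$ by $\varphi_s$. The associated rescaled flow is $\varphi_s^*\bg$. The function $r$ differs by a bounded amount from the distance to a minimum point $o$ of $\bF$, and the volume grows at most like $r^n$; see~\cite{HM11}. If the curvature is bounded, then $\bX r=r/2+O(1/r)$.

\begin{prop}[Decay and rigidity]\label{propcyl}\
\begin{enumerate}
\item On a shrinker with round ends, there is $\gamma_0\in(0,\frac13)$ such that $\Lambda+\abs{\nabla^j\Rm}\le C_jr^{-\gamma_0}$ for all $j\ge1$.
\item A complete rescaled flow on $(-\infty,0]$ with $\Lambda\le\eps_0$ everywhere consists of round cylinders.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The function $\mu(\varrho)=\sup_{r\ge\varrho}\Lambda$ tends to zero. Corollary~\ref{corhalf} gives $\mu(\varrho)\le\frac12\mu(e^{-L_0}\varrho)$ for large $\varrho$, which implies polynomial decay.

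(2) Put $\mu(s)=e^{-3s/4}\sup_{s'\le s}\sup\Lambda(\cdot,s')$. Corollary~\ref{corhalf} gives $\mu(s)\le\frac12\sup_{[s,s+L_0]}\mu$ for $s\le-L_0$. So $\mu$ is bounded, that is, $\Lambda\le Ce^{3s/4}$.

Define $\Lambda'\le\Lambda$ by replacing $\mathcal O_k$ with the cone over it. If $\Lambda'$ vanishes identically at all very negative times, we are done by uniqueness of the Ricci flow. Otherwise, by almost maximizing $e^{-3s/4}\Lambda'$ on $\{s\le-i\}$, we find $(x_i,s_i)$ with $s_i\to-\infty$, $0<\eps_i=\Lambda'(x_i,s_i)\to0$, and
\[
\Lambda'\le2\eps_ie^{3(s-s_i)/4}\quad\text{for }s\le s_i .
\]
Suppose that $k\ge2$, and pass to the unrescaled flow with time $t=-e^{-s}$. Along the worldline of $x_i$, the equation $\partial_t\RRR=\Delta\RRR+2\abs{\Rc}^2$ gives $\partial_t\RRR^{-1}=-\frac2k+O(\eps_i(t_i/t)^{3/4})$. Define $T_i=o(\abs{t_i})$ by $(T_i-t_i)\RRR(x_i,t_i)=k/2$. Then $(T_i-t)\RRR(x_i,t)=\frac k2+O(\eps_i(t_i/t)^{3/4})$. Now rescale the flow about $T_i$ instead of $0$, and let $t_i$ correspond to $s=0$. Since $\abs{\nabla\RRR}\le C\Lambda'$ and $\Lambda\le C(\Lambda'+\abs{\RRR-k/2})$, Lemma~\ref{lemlin} applies with $I=(-\infty,0]$ and $w=Ce^{3s/4}$. If $k=0$, it applies without changing the center.

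Letting $s\to-\infty$ gives $q_1=q_2=0$, and the choice of $T_i$ gives $q_0=0$. So $\Lambda'=o(\eps_i)$ at the base point, a contradiction.
\end{proof}

\section{The Soliton Operator and its {\L}ojasiewicz Inequality}\label{secloj}

Fix a normalized shrinker $(N,\bg,\bF)$ with round ends and entropy $\Theta$. Derivatives and norms refer to $\bg$ unless indicated otherwise. The tensor $\Pi=2\Rc_{\bg}$ satisfies $\Div_{\bF}\Pi=0$. By Proposition~\ref{propcyl}, up to errors $O(r^{-\gamma_0})$ it is a parallel projection, and $\Rm$ is unchanged when $\Pi$ is applied to any of its indices. Set
\[
\norm h_j(x)=\norm h_{C^{j,1/2}(B(x,1))},\qquad[h]=\norm{\Pi h}_2+\norm{\nabla h}_1+r^{-\gamma_0}\norm h_0 .
\]
Thus $[h]$ almost ignores constant horizontal tensors, which do not change the isometry type of $\sC_k$.

Let $\sU$ be a finite--dimensional space of smooth compactly supported vector fields, with the $C^3$ norm. For $g=\bg+h$ and $U\in\sU$, define
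\begin{gather*}
W(g)^l=g^{ij}\big(\Gamma^l_{ij}-\bar\Gamma^l_{ij}\big)+\tfrac12\Pi^{lm}\nabla_m\scal{\Pi,h},\qquad X=\bX-W(g)+U,\\
E(h,U)=-2\Rc_g+g-\Lie_Xg .
\end{gather*}
The first term of $W$ is DeTurck's vector field, and we call the second $W_1$. The usual formula for the Ricci--DeTurck operator~\cite{Shi89} and the soliton equation give
\begin{align*}
E(h,0)_{ij}={}&g^{ab}\nabla_a\nabla_bh_{ij}-\nabla_{\bX}h_{ij}+(\bg^{ab}-g^{ab})\bg^{pq}\big(g_{ip}\bar R_{jaqb}+g_{jp}\bar R_{iaqb}\big)\\
&+(\Lie_{W_1}g)_{ij}+g^{-1}*g^{-1}*\nabla h*\nabla h .
\end{align*}
Note that the curvature is always contracted with a factor $h$. Hence $E(h,0)=\LL h+Q(h)$, where $\LL h=\Delta_{\bF}h+2\Rm(h)+\Lie_{W_1}\bg$ and, for small $\norm h_2$,
\begin{equation}\label{Qest}
\norm{\LL h+\nabla_{\bX}h}_0\le C[h],\qquad\norm{Q(h)}_0\le C\norm h_2[h],\qquad\norm{DQ_h(h')}_0\le C\norm h_2\norm{h'}_2 .
\end{equation}
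In the same way, if $\RRR'$ is the linearized scalar curvature,
\begin{equation}\label{Rest}
\abs{\RRR_g-\RRR_{\bg}-\RRR'(h)}\le C\norm h_2[h].
\end{equation}

We use boxes that move with the drift,
\[
\sB_L(x,s)=\{(\varphi_\sigma(x'),s+\sigma):d(x,x')\le L,\ \abs\sigma\le L\},
\]
and write $\sB_L^-$ for the part with $\sigma\le0$. On such a box, $r=e^{\sigma/2}r(x)+O_L(1)$. After pulling back by $\varphi_\sigma$, our equations have bounded coefficients. We also need the auxiliary operator
\[
Ah=\Delta_{\bF}h-\Pi^2h-h\Pi^2-r^{-1}h .
\]

\begin{lemma}[Local estimates]\label{lemlocal}
There are $L,r_0,C$ with the following property. Let $r(x)\ge r_0$, and let $\partial_sh=\LL h+G$ near the box about $(x,s)$ indicated below. Then at $(x,s)$,
\begin{align}
[h]&\le\tfrac14\sup_{\sB_L}[h]+C\sup_{\sB_L}\big(\norm G_0+r^{-\gamma_0}\norm h_0\big),\label{loca}\\
[h]&\le\tfrac14\sup_{\sB^-_L}[h]+C\sup_{\sB^-_L}\big(\norm G_0+r^{-\gamma_0}\norm h_0\big)+C\abs{\RRR'(h)},\label{locb}\\
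\norm h_2&\le\tfrac14\sup_{\sB_L}\frac{\norm h_2}{\max\{e^{\sigma/4},e^{3\sigma/4}\}}+C\sup_{\sB_L}\norm G_0 .\label{locc}
\end{align}
Estimate~\eqref{loca} also holds with $A$ in place of $\LL$.
\end{lemma}

\begin{proof}
We first prove a Liouville theorem on $\sC_k$. Let $\partial_sh=\LL h$ on $(-\infty,s_1]$, with $\Pi h$ and $\nabla h$ bounded. We claim that
\begin{equation}\label{liou}
h=c\,e^sg_S+H,\qquad c\in\RR,\quad H\text{ constant and horizontal}.
\end{equation}
The bounded function $v=\scal{\Pi,h}$ solves $\partial_sv=\Delta_yv-\frac12y\cdot\nabla_yv+2\Delta_Sv+v$. The factor $2$ is due to $W_1$. By~\eqref{sphere}, the part of $v$ with zero spherical mean decays exponentially forward in time, so it vanishes. Then $\nabla_y^3v$ decays as well and vanishes. So $v$ is a bounded polynomial in $y$, and hence a multiple of $e^s$. It follows that $W_1=0$. The vertical trace--free and the mixed components of $h$ now decay forward in time, and so does the gradient of each horizontal component. All of them vanish, which proves~\eqref{liou}. For $A$, all components of $\Pi h$ decay, and we get~\eqref{liou} with $c=0$.

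Suppose that~\eqref{loca} or~\eqref{locb} fails for solutions $h_i$ at $(x_i,0)$, with $L=C=i$ and $r(x_i)\to\infty$ as fast as we like. Normalize $\sup[h_i]=1$. Then $[h_i](x_i,0)>\frac14$, while $G_i$ and $r^{-\gamma_0}h_i$ tend to zero. In the charts from the proof of Lemma~\ref{lemlin}, the metric $\varphi_\sigma^*\bg$ differs from the cylindrical flow by $O(r^{-\gamma_0})$ on compact sets. Subtract from $h_i$ the solution $H_i$ given by its horizontal part at the center. The differences are locally bounded and solve the equation up to $o(1)$.

Interior Schauder estimates require only spatial H\"older continuity of the source~\cite{Bra69}. They apply here because the principal part on $\sC_k$ is triangular: one estimates first $v$ and then $h$. So a subsequence converges, locally in $C^{2,1/2}$ at each time, to a solution of the form~\eqref{liou}. In case~\eqref{loca}, the bound for $s\to+\infty$ forces $c=0$. In case~\eqref{locb}, we have $\RRR'(h)=0$ at the center, which also forces $c=0$. This contradicts $[h_i](x_i,0)>\frac14$.

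For~\eqref{locc}, argue in the same way without subtracting $H_i$. The limit is bounded by $\max\{e^{s/4},e^{3s/4}\}$, so $H=0$ and $c=0$.
\end{proof}

Fix $\gamma\le\gamma_0/4$ with $\gamma L\le1/10$. For $\beta\in\{\gamma,2\gamma\}$, let $\sX_\beta$ and $\sY_\beta$ be the Banach spaces of symmetric two--tensors with norms
\[
\norm h_{\sX_\beta}=\sup\abs h+\sup r^\beta\big([h]+\norm{\nabla_{\bX}h}_0\big),\qquad\norm G_{\sY_\beta}=\sup r^\beta\norm G_0 .
\]
We write $\sX=\sX_\gamma$ and $\sY=\sY_\gamma$. The estimates~\eqref{Qest} hold for complex $h$ as well. So $E$ is an analytic map from a neighborhood of $0$ in $\sX\times\sU$ to $\sY$.

\begin{lemma}\label{lemA}
The operator $A:\sX_\beta\to\sY_\beta$ is an isomorphism. The operator $\LL:\sX\to\sY$ has finite--dimensional kernel and closed range.
\end{lemma}

\begin{proof}
Kato's inequality gives $(\Delta_{\bF}-r^{-1})\abs h\ge-\abs{Ah}$. For suitable $C_1,C_2$, the positive bounded function $b=C_1-C_2r^{-\beta}$ satisfies $(\Delta_{\bF}-r^{-1})b\le-r^{-\beta}$. Moreover,
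\begin{equation}\label{super}
(\Delta_{\bF}-r^{-1})(e^{\bF/2}+C)\le0
\end{equation}
for large $C$. By exhaustion and the maximum principle, each $G\in\sY_\beta$ is $Ah$ for a unique bounded $h$, and $\abs h\le C\norm G_{\sY_\beta}$. Schauder estimates in moving boxes give the same bound for $[h]$. Iterating~\eqref{loca} improves it to $[h]\le Cr^{-\beta}\norm G_{\sY_\beta}$, and the equation then bounds $\nabla_{\bX}h$.

Next let $h\in\sX$. Multiply~\eqref{loca} by $r^\gamma$, absorb the first term, and use interior estimates on $\{r\le r_0\}$. This bounds $\sup r^\gamma[h]$ by the right side of
\[
\norm h_{\sX}\le C\big(\norm{\LL h}_{\sY}+\sup r^{-\gamma}\norm h_0\big).
\]
The full inequality follows, since~\eqref{Qest} bounds $\nabla_{\bX}h$ and integration along $\bX$ bounds $\abs h$. The last term is a compact seminorm on $\sX$, which proves the second claim.
\end{proof}

We measure the entropy of $z=(h,U)$ by an explicit integral, which avoids solving for a potential:
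\[
F(z)=\log\int_N(4\pi)^{-n/2}e^{-\Psi}\,dV_g,\qquad\Psi=\abs X_g^2-2\Div_gX-\RRR_g+n .
\]
For small complex $z$ we have $\Psi=(1+O(\norm z))\bF+O(1)$, so $F$ is analytic near $0$. If $X=\nabla^gf+V$ for a function $f$, then
\begin{equation}\label{Psi}
\Psi=f-\sP+\abs V^2_g-2\Div_fV .
\end{equation}
In particular, $F(0)=\Theta$.

\begin{prop}[{\L}ojasiewicz inequality]\label{proploj}
There is $\vartheta\in(0,\frac18]$ such that, for all $z$ near $0$ in $\sX\times\sU$,
\[
\abs{F(z)-\Theta}\le C\big(\norm{dF(z)}+\norm{E(z)}_{\sY}\big)^{1+\vartheta}.
\]
\end{prop}

\begin{proof}
A Banach space is \emph{injective} if every bounded operator from a subspace of another Banach space into it extends boundedly to the whole space. The space $\ell^\infty$ is injective by the Hahn--Banach theorem, and so are its complemented subspaces. Wavelet expansion identifies $C^{0,1/2}(\RR^n)$ with $\ell^\infty$; see~\cite[Chapter~6]{Mey92}. By a uniform partition of unity, $\sY$ is isomorphic to a complemented subspace of an $\ell^\infty$--sum of copies of this space. So $\sY$ is injective, and by Lemma~\ref{lemA} so is $\sX\times\sU$.

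By Lemma~\ref{lemA}, $DE(0)$ has closed range and a finite--dimensional kernel $K$. Let $\pi$ be a bounded projection onto $K$. The inverse of $DE(0)|_{\ker\pi}$ is defined on the range, and by injectivity it extends to a bounded operator $J:\sY\to\ker\pi$. The analytic map $\pi+JE$ has derivative equal to the identity at $0$. Let $Z$ be its local inverse. Then
\[
\norm{z-Z(\pi z)}\le C\norm{E(z)}_{\sY}.
\]
Put $F_K=F\circ Z|_K$ and $\mu=\norm{dF(z)}+\norm{E(z)}_{\sY}$. Taylor's formula gives $\abs{F(z)-F_K(\pi z)}\le C\mu^2$ and $\abs{dF_K(\pi z)}\le C\mu$. The claim follows from the finite--dimensional inequality $\abs{F_K-F_K(0)}\le C\abs{dF_K}^{1+\vartheta}$ of {\L}ojasiewicz~\cite{Loj65}.
\end{proof}

\section{The Gauge --- Existence and Estimates}\label{secgauge}

This section is devoted to the following statement. The shrinker is that of Section~\ref{secloj}.

\begin{prop}[Convergence]\label{propconv}
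Let $(M_i,g_i(s),f_i(s),p_i)$ be controlled flows with uniform constants, converging on compact subsets of space--time to $(N,\varphi_s^*\bg,\varphi_s^*\bF)$. Assume the following.
\begin{enumerate}
\item Each entropy function $\theta_i$ is either constant or bounded above by $\Theta$.
\item There are $\lambda_i\to\infty$ such that no wide cylinder is a subsequential limit of $(M_i,g_i(s_i),x_i)$ with $s_i\ge0$ and $d_{g_i(s_i)}(p_i,x_i)\le\lambda_ie^{s_i/4}$.
\end{enumerate}
Then for each large $i$ there are embeddings $\psi_s$ into $M_i$ of domains exhausting $N$, with $\psi_s(o)$ at bounded distance from $p_i$, such that $\psi_s^*(g_i(s),f_i(s))$ converges locally smoothly at rate $s^{-c}$. The limit metric is uniformly equivalent to $\bg$, and $\abs{\Theta-\theta_i(s)}\le Cs^{-1-c}$.
\end{prop}

We drop the index $i$ and write $o(1)$ for quantities that tend to zero as $i\to\infty$. By~\eqref{fbounds}, $\theta(0)=\Theta+o(1)$.

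The constants are chosen in the following order. The space $\sU$ is fixed in the proof of Lemma~\ref{lemV} and depends only on $N$. We then enlarge $r_0$ so that $r_0\gg L$ and the boxes of Lemma~\ref{lemlocal} avoid the supports of $\sU$. We take $\vartheta$ from Proposition~\ref{proploj} and put $\eps=\vartheta/100$ and $\kappa=\min\{1/6,1/(10L)\}$. Next we choose $\eta>0$ small, and finally $i$ large. No constant $C$ depends on $i$ or on the time $s_*$ below.

\subsection*{The gauge}

Let $\rho(s)=\rho_0e^{s/4}$, where $\rho_0\to\infty$ sufficiently slowly with $i$. We look for embeddings $\psi_s:\{r\le\rho(s)+5\}\to M$ and for $U(s)\in\sU$. Denote the pulled back metric and potential by $g=\bg+h$ and $f$, and put $V=X-\nabla^gf$, where $X=\bX-W(g)+U$. We require
\begin{equation}\label{gauge}
\partial_s\psi_s=-d\psi_s(X),\qquad V\perp\sU\ \text{ in }L^2(e^{-\bF}dV_{\bg}).
\end{equation}
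The second condition determines $U$. It follows that
\begin{equation}\label{evol}
\dot h:=\partial_sh=E(h,U)=-2\sS-\Lie_Vg,\qquad\partial_sf=-\tr\sS-Vf .
\end{equation}
We call the gauge \emph{good} on $[0,s_*]$ if on $\{r\le\rho(s)\}$
\begin{equation}\label{good}
[h]\le2\eta,\qquad\abs h\le2\sqrt\eta,\qquad\norm U\le2\eta,\qquad\abs{f-\bF}(o)\le2 .
\end{equation}
Interior estimates in moving boxes then bound all derivatives of $h$.

Short--time existence is obtained as for DeTurck's gauge. For the inverse of $\psi_s$, equation~\eqref{gauge} is the harmonic map heat flow with additional terms. We remove the drift by using $\varphi_s^*\bg$ as the target metric. At $h=0$ the principal symbol is $-\abs\xi^2-\Pi\xi\otimes\Pi\xi$, so the system is strongly parabolic. The term $U$ has finite rank, and its linearization is of lower order. To start at a time $s_1$, pull the flow back by $\psi_{s_1}$ and interpolate it with the flow of $N$ in a unit collar of the boundary. This gives complete metrics of bounded geometry on $N$. The contraction principle in parabolic H\"older spaces yields a solution for a uniform time, with uniform bounds and continuous dependence on the data. We discard the collar afterwards.

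By continuous dependence, for any fixed $s_0$ a good gauge exists on $[0,s_0]$ when $i$ is large, with $h$, $U$ and $f-\bF$ uniformly $o(1)$. In the next four lemmas we assume that it has been continued to a good gauge on $[0,s_*]$, and we put
\[
m(s)=\min\{s,s_*-s\}.
\]

\begin{lemma}[Decay of $h$]\label{lemdecay}
With $C$ independent of $\eta$, we have $\abs h\le C\eta^{3/4}$ on $\{r\le\rho(s)\}$, and $[h]\le C\eta^{3/4}r^{-2\gamma}$ on $\{r\le e^{m(s)/8}\}$.
\end{lemma}

\begin{proof}
The function $b=r^{-2\gamma}+(r/\rho)^{2\gamma}+e^{-\gamma m}$ is at most twice its central value on each box $\sB_L$. It is bounded below where $r\le r_0$, $r\ge e^{-2L}\rho$ or $m\le L$. At all other points we apply~\eqref{loca} with $G=Q(h)$. Taking the geometric mean of the first two bounds in~\eqref{good} gives $r^{-\gamma_0}\norm h_0\le C\eta^{3/4}r^{-2\gamma}$. Hence $\mu=\sup[h]/b$ satisfies $\mu\le(\frac12+C\sqrt\eta)\mu+C\eta^{3/4}$, and so $[h]\le C\eta^{3/4}b$. This proves the second claim.

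For $r\ge r_0$, \eqref{Qest} gives $\abs{(\partial_s+\nabla_{\bX})h}\le C[h]$. Follow a flow line of $\partial_s+\bX$ backward until $r=r_0$ or $s=0$, where $\abs h\le C\eta$. The integral of $b$ along this line is bounded, which proves the first claim.
\end{proof}

Let $\zeta$ be a cutoff function equal to $1$ on $\{r\le\rho/2\}$ and supported in $\{r\le3\rho/4\}$. Let $\norm\cdot_w$ be the norm of $L^2(e^{-\bF}dV_{\bg})$. We define a slowly varying bound for the entropy production by
\[
D(s)^2=\big(\norm{\zeta V(0)}_w^2+e^{-\rho_0}\big)e^{-\kappa s}+\int_0^\infty e^{-\kappa\abs{s-s'}}\theta'(s')\,ds' .
\]
Then $\sup D=o(1)$, $\delta\le CD$ and $D(s')^2\le e^{\kappa\abs{s-s'}}D(s)^2$.

\begin{lemma}[Gaussian bounds for the velocity]\label{lemV}
For every $j$, on $\{r\le\rho(s)/3\}$,
\[
\abs{\nabla^j\sS}+\abs{\nabla^jV}+\abs{\sP-\theta}+\norm{\partial_sU}\le C_jD^{1-\eps}e^{\bF/2}.
\]
\end{lemma}

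\begin{proof}
By~\eqref{good} and~\eqref{fbounds}, the point $\psi_s(o)$ is at bounded distance from $p$, and $d\circ\psi_s\le(1+C\sqrt\eta)r+C$. In particular, $\sS$, $\sP$, $V$ and their derivatives are bounded by powers of $r$. Put $\eps'=\eps/10$. Where $\bF\le(2-\eps')\log(1/D)$, estimate~\eqref{fsharp} gives $f\le(1+C\sqrt\eta)\bF+C$, provided $\eta$ is small. We use~\eqref{Spoint} there and the polynomial bounds elsewhere. For all $j$ and $l$ this gives
\begin{equation}\label{Sbar}
\abs{\nabla^j\sS}+\abs{\sP-\theta}\le CD^{1-2\eps'}e^{\bF/2}r^{-l}.
\end{equation}

Differentiate $V=\bX-W(g)+U-\nabla^gf$ using~\eqref{evol}. Since $[V,\nabla^gf]=[V,X]$, we obtain
\begin{equation}\label{Veq}
\partial_sV=\partial_sU+DW_g(\Lie_Vg)+[V,X]+G,\qquad G=2DW_g(\sS)-2\sS(\nabla^gf)+\nabla^g\tr\sS .
\end{equation}
Here
\[
DW_g(\Lie_Vg)+[V,X]=\Delta_{\bF}V+\Pi\nabla\scal{\Pi,\nabla V}+a*\nabla^2V+O(\abs{\nabla V}+\abs V),
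\]
with $\abs a+\abs{\nabla a}\le C\sqrt\eta$. The second term is a nonpositive operator, because $\Div_{\bF}\Pi=0$. Integrating $\Div_{\bF}(\abs Y^2\bX)$ gives $\norm{rY}_w\le C(\norm{\nabla Y}_w+\norm Y_w)$ for compactly supported vector fields $Y$. This allows us to absorb the term with $a$ after integration by parts. We pair~\eqref{Veq} with $\zeta^2V$. The term $\partial_sU$ drops out by~\eqref{gauge}, and we find
\[
\frac d{ds}\norm{\zeta V}_w^2\le-\norm{\nabla(\zeta V)}_w^2+C_1\norm{\zeta V}_w^2+C\norm{\zeta G}_w^2+Ce^{-\rho},
\]
where $C_1$ depends only on $N$.

The bound for $\norm{rY}_w$ also shows that weighted $H^1$ embeds compactly into weighted $L^2$. We therefore choose $\sU$ so large that $(C_1+1)\norm Y_w^2\le\norm{\nabla Y}_w^2$ for all $Y\perp\sU$. Then~\eqref{Sbar} and Gronwall's inequality give $\norm{\zeta V}_w\le CD^{1-2\eps'}$. Interpolation with the polynomial bounds gives the pointwise estimates for $V$. Pairing~\eqref{Veq} with $\sU$ bounds $\partial_sU$.
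\end{proof}

The next step replaces the Gaussian factor by a small power of $r$. It uses that the gauge remains good in the future of the given time.

\begin{lemma}[The velocity at large distance]\label{lemfar}
On $\{r\le\rho(s)-2\}$ we have
\[
\norm{\dot h}_2\le C\big(D^{1-\eps}r^{1/2}+e^{-\kappa m/2}r^{3/2}\big).
\]
\end{lemma}

\begin{proof}
Call the bracket $b$. The estimate holds for $r\le r_0$ by~\eqref{evol} and Lemma~\ref{lemV}. It holds where $r\ge e^{\kappa m}$ or $m\le L$, because $\norm{\dot h}_2\le Cr$. At all other points, apply~\eqref{locc} to $\partial_s\dot h=\LL\dot h+DQ_h(\dot h)$. On $\sB_L(x,s)$ we have $b\le2\max\{e^{\sigma/4},e^{3\sigma/4}\}\,b(x,s)$. So at these points $\norm{\dot h}_2/b$ is at most $\frac12+C\sqrt\eta$ times its supremum, and the supremum is attained among the points treated first.
\end{proof}

\subsection*{The {\L}ojasiewicz inequality along the flow}

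\begin{lemma}\label{lemflow}
Put $\dd=D(s)+e^{-\kappa\gamma m(s)/8}$. Then $\abs{\Theta-\theta(s)}\le C\dd^{1+\vartheta/2}$ for $s\in[0,s_*]$.
\end{lemma}

\begin{proof}
We may assume that $\dd$ is as small as we like. Put $\ell=\log(1/\dd)$, $r_1=4\sqrt\ell$ and $r_2=\dd^{-1/\gamma}\le e^{\kappa m/8}$.

\emph{Step 1: A tilted slice.} Let $\sigma\ge0$ be a fixed smooth function of $r/r_1$ which vanishes for $r\le r_1$ and equals $2\log(r/r_1)$ for $r\ge2r_1$. On $\{r\le4r_2\}$ define
\[
h'(x)=h(x,s+\sigma(x)).
\]
Since $\sigma\le m/2$ there, the slice lies in the region where $[h]\le C\eta^{3/4}r^{-2\gamma}$. Near the slice, Lemma~\ref{lemfar} gives
\[
\norm{\dot h}_2\le Cr^\kappa\big(D(s)^{1-\eps}r^{1/2}+e^{-\kappa m(s)/2}r^{3/2}\big)\le C\dd^{1-\eps}r^{2/3}.
\]
For $r\ge r_0$, interior estimates in moving boxes give $\abs{\nabla^j\partial_s^l\dot h}\le C\dd^{1-\eps}r^{2/3+l}$. All derivatives of $\sigma$ are $O(1/r)$. Hence, by the chain rule,
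\[
E(h',U(s))=(1-\bX\sigma)\,\dot h+O\big(\dd^{1-\eps}r^{-1/3}\big)
\]
in $C^1$. For $r\ge2r_1$ we have $1-\bX\sigma=O(r^{-2})$, while $r_1$ is only logarithmic in $\dd$. Therefore
\begin{equation}\label{Eslice}
\norm{E(h',U(s))}_0\le C\dd^{1-2\eps}r^{-1/3},\qquad[h']+\norm{\nabla_{\bX}h'}_0\le C\eta^{3/4}r^{-2\gamma}.
\end{equation}
The bound on $\nabla_{\bX}h'$ follows from the other two by~\eqref{Qest}.

\emph{Step 2: Extension to $N$.} Let $\chi$ be a cutoff function equal to $1$ on $\{r\le3r_2\}$ and supported in $\{r<4r_2\}$. Put $h''=A^{-1}(\chi Ah')$. By Lemma~\ref{lemA}, $\norm{h''}_{\sX_{2\gamma}}\le C\eta^{3/4}$. Since $A(h''-h')=0$ on $\{r\le3r_2\}$, comparison with~\eqref{super} shows that $h''-h'$ and its derivatives are $O(e^{-r_2})$ on $\{r\le2r_2\}$. Let $\hat h$ interpolate from $h'$ to $h''$ in $\{r_2\le r\le2r_2\}$, and put $z=(\hat h,U(s))$.

Then $\norm{\hat h}_{\sX_{2\gamma}}\le C\eta^{3/4}$ with $C$ independent of $\eta$, so Proposition~\ref{proploj} applies to $z$. For $r\ge r_2$ we have $\norm{E(z)}_0\le Cr^{-2\gamma}\le C\dd\,r^{-\gamma}$. Together with~\eqref{Eslice}, this gives
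\begin{equation}\label{Ez}
\norm{E(z)}_{\sY}\le C\dd^{1-2\eps}.
\end{equation}

\emph{Step 3: Comparison of the entropies.} On $\Omega=\{\bF\le\frac32\ell\}\subset\{r\le r_1\}$, the metric and vector field of $z$ are those of the flow at time $s$. By~\eqref{Psi},
\[
e^{-\Psi}=e^{\theta+\xi}e^{-f}\quad\text{on }\Omega,\qquad\xi=\sP-\theta+2\Div_fV-\abs V_g^2 .
\]
Lemma~\ref{lemV} gives $\abs\xi+\abs V+\abs{\nabla V}\le C\dd^{1-\eps}e^{\bF/2}r^C\le1$ on $\Omega$. Since $\Psi=(1+O(\sqrt\eta))\bF+O(1)$ on $N$, the same expansion holds for $f$ on $\Omega$. Hence
\begin{equation}\label{xi}
\int_\Omega\big(\xi^2+\abs V^2+\abs{\nabla V}^2+\abs\sS^2\big)\,d\nu\le C\dd^{2-4\eps},\qquad\int_{\{\bF\ge\frac32\ell-1\}}r^2e^{-\Psi}dV\le C\dd^{7/5}.
\end{equation}
Let $\chi$ now be a cutoff function supported in $\Omega$ and equal to $1$ on $\{\bF\le\frac32\ell-1\}$. We regard it as a function on $M$. Then $\int\abs{\nabla\chi}^2d\nu\le C\dd^{7/5}$, and $\chi=1$ on a set whose measure is bounded below. The Poincar\'e inequality~\eqref{poinc} and~\eqref{xi} give $\nu(\{\chi<1\})\le C\dd^{7/5}$.

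The function $\sP-\theta$ has mean zero and bounded moments of every order. By H\"older's inequality, $\int\chi(\sP-\theta)\,d\nu=O(\dd^{5/4})$. Also $\int\chi\Div_fV\,d\nu=-\int V\chi\,d\nu=O(\dd^{5/4})$, where $V\chi$ is the derivative of $\chi$ along $V$. Thus
\begin{equation}\label{Fz}
e^{F(z)-\theta}=\int\chi e^\xi d\nu+O(\dd^{5/4})=1+O(\dd^{5/4}).
\end{equation}

A unit variation of $z$ induces variations $g_1$ of $g$ and $X_1$ of $X$ which are bounded in $C^2$ and $C^1$, respectively. The variation of $F$ is the mean, with respect to $e^{-\Psi}dV_g$, of
\[
-g_1(X,X)-2\scal{X,X_1}+2\Div X_1+X(\tr g_1)+\Div\Div g_1-\Delta\tr g_1-\scal{\Rc,g_1}+\tfrac12\tr g_1,
\]
where all operations refer to $g$. By~\eqref{xi} and~\eqref{Fz}, we may replace the measure by $\chi\,d\nu$ and $X$ by $\nabla^gf$, at a cost of $O(\dd^{1-3\eps})$. Integration by parts then leaves $-\int\chi\scal{\sS,g_1}\,d\nu$, up to terms involving derivatives of $\chi$, which are $O(\dd^{5/4})$. So $\norm{dF(z)}\le C\dd^{1-3\eps}$.

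The lemma follows from this bound, \eqref{Ez}, \eqref{Fz} and Proposition~\ref{proploj}.
\end{proof}

\begin{cor}[Finite length]\label{corlength}
For $1\le s\le s_*$ we have $\abs{\Theta-\theta(s)}\le Cs^{-1-\vartheta}$ and $\int_s^{s_*}D^{1-\eps}\le Cs^{-\vartheta/4}$. In particular, $\int_0^{s_*}D^{1-\eps}=o(1)$ uniformly in $s_*$.
\end{cor}

\begin{proof}
If $\theta$ is constant, then $D$ decays exponentially and we apply Lemma~\ref{lemflow} at $s_*/2$. Otherwise $\mu=\Theta-\theta$ is nonnegative and nonincreasing. The definition of $D$ gives
\[
\int_s^{2s}D^2\le C\mu(s/2)+Ce^{-cs}.
\]
For $1\le s\le s_*/4$, apply Lemma~\ref{lemflow} at a minimum point of $D$ in $[s,2s]$. This yields
\[
\mu(2s)\le C\big(s^{-1}\mu(s/2)+e^{-cs}\big)^{\frac12+\frac\vartheta4}.
\]
The exponent is less than $1$, and $(2+\vartheta)(\frac12+\frac\vartheta4)\ge1+\vartheta$. By induction, $\mu(s)\le Cs^{-1-\vartheta}$ for $s\le s_*/2$, and by monotonicity for $s\le s_*$. H\"older's inequality now gives $\int_s^{2s}D^{1-\eps}\le Cs^{-\vartheta/4}$, and we sum over dyadic intervals. The last assertion follows because $\sup D=o(1)$.
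\end{proof}

\begin{proof}[Proof of Proposition~\ref{propconv}]
We continue the gauge in steps of fixed length $\tau$. Suppose that it is good on $[0,s_1]$, and that at time $s_1$ the bounds~\eqref{good} hold on $\{r\le\rho(s_1)+20\}$ with $1$ in place of each factor $2$. This is true for $s_1=s_0$. Short--time existence continues the gauge to $s_*=s_1+\tau$, with the bounds~\eqref{good}, where $\tau=\tau(\eta)>0$. The new domain is transported by $\bX$ up to a bounded velocity, so it contains $\{r\le\rho(s_1)e^{3(s-s_1)/8}+5\}$. In particular, the gauge is good on $[0,s_*]$.

We must recover the improved bounds at $(x,s_*)$ for $r(x)\le\rho(s_*)+20$. The new domain grows faster than $\rho$. So for any fixed $L_2$, the box $\sB^-_{L_2}(x,s_*)$ lies in the region where~\eqref{good} holds, provided $s_0$ and $i$ are large. Interior estimates on this box renew the bounds for the higher derivatives of $h$. The improved bound on $\abs h$ follows from Lemma~\ref{lemdecay} at time $s_1$ and integration along $\partial_s+\bX$.

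Next we treat $[h]$ for large $r(x)$. Given $\eps_1>0$, there is $L_1$ such that for large $i$ the following holds. If $s\ge L_1$, $d(x')\le\lambda_ie^{s/4}$ and $\Lambda\le\eps_0$ on $P^-_{L_1}(x',s)$, then $\Lambda(x',s)\le\eps_1$. Indeed, a sequence of counterexamples would converge to an ancient flow with $\Lambda\le\eps_0$. By Proposition~\ref{propcyl}, this flow consists of round cylinders. It exists for all later times, so the cylinders are critical or wide. The second assumption excludes wide ones. So $\Lambda=0$ in the limit, a contradiction.

For $L_2$ large, the image of $\sB^-_{L_2}(x,s_*)$ contains $P^-_{L_1}(\psi_{s_*}(x),s_*)$. On it $\Lambda\le\eps_0$, if $\eta$ is small and $r(x)$ is large. Hence $\Lambda\le\eps_1$ at the center, and~\eqref{Rest} gives $\abs{\RRR'(h)}\le C(\eps_1+r^{-\gamma_0}+\eta^{3/2})$. By~\eqref{locb},
\[
[h](x,s_*)\le\tfrac12\eta+C\big(\eps_1+r^{-\gamma_0}+\eta^{3/2}\big),
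\]
with $C$ independent of $\eta$. We take $\eps_1=\eta^2$. Then $[h](x,s_*)\le\eta$ outside a compact set $K$ which does not depend on $i$ or $s_*$.

On $K$, we integrate~\eqref{evol} in time, using Lemma~\ref{lemV} and Corollary~\ref{corlength}. This shows that $h$, $f-\bF$ and $U$ are $o(1)$, together with their derivatives. All the improved bounds are recovered, and the gauge exists for all $s\ge0$.

The same integration now shows that $h$ and $f$ converge locally smoothly at rate $s^{-\vartheta/4}$. The limit metric is uniformly equivalent to $\bg$ by~\eqref{good}. The entropy estimate is in Corollary~\ref{corlength}.
\end{proof}

\section{The Proofs of the Main Theorems}\label{secproofs}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Let $s_i\to\infty$ be a sequence producing $(N,\bg,\bF)$, and put $g_i(s)=\wt g(s_i+s)$ and $f_i(s)=\wt f(s_i+s)$. These flows are uniformly controlled by Lemma~\ref{lemcontrolled}. They converge to the flow of $N$, and $\theta_i\le\Theta(p)=\Theta$ by~\cite{MM15}. A point with $d_{g_i(s)}(p,x)\le s_ie^{s/4}$ is at unrescaled distance at most $s_ie^{-s_i/2}$ from $p$. So the second assumption of Proposition~\ref{propconv} holds with $\lambda_i=s_i$.

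Fix a large $i$, and let $(g_\infty,f_\infty)$ be the limit given by the proposition. The metric $g_\infty$ is complete, and $\psi_s(o)$ stays at bounded distance from $p$. Hence every blow--up limit at $p$, with its potential, is isometric to $(N,g_\infty,f_\infty)$. This applies in particular to $(N,\bg,\bF)$. Composing $\psi_s$ with the resulting isometry and shifting $s$ back gives the stated estimates.
\end{proof}

\begin{lemma}\label{lemends}
Let $(N^4,\bg,\bF)$ be a shrinker with bounded curvature whose Ricci flow is noncollapsed at all scales. Then each of its limits at infinity is a critical or a wide cylinder.
\end{lemma}

\begin{proof}
Let $x_j\to\infty$. The functions $(\bF-\bF(x_j))/\abs{\nabla\bF(x_j)}$ have unit gradient at $x_j$, and their Hessians tend to zero. Hence the limit of the Ricci flow of $N$ based at $x_j$ splits off a line, as in~\cite{Nab10}. The other factor is a complete noncollapsed three--dimensional flow on $(-\infty,0)$ with $\abs{\Rm}\le C/\abs t$. Such a flow is flat, or it is covered by a shrinking round $S^3$ or $S^2\times\RR$; see~\cite{Ni10,Hal18,Zha17}. As it exists for all $t<0$, the sphere has radius at least $\sqrt{2(k-1)}$ at $t=-1$.
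\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfour}]
Any blow--up limit $N$ at $p$ satisfies the assumptions of Lemma~\ref{lemends}, by Perelman's noncollapsing theorem. By a diagonal argument, its limits at infinity are nearby limits at $p$, so they are not wide. Thus $N$ has round ends, and Theorem~\ref{thmmain} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcoll}]
Suppose that $(M,\wt g(s_j),p_j)$ converges to a wide cylinder. The flows $(T-t_j)^{-1}g(T+(T-t_j)t)$ then converge, for $-1\le t<0$, to a cylindrical flow whose geometry stays bounded up to $t=0$. So there is $\varrho>0$ such that, for every fixed $t<0$ and all large $j$, the ball of radius $\varrho$ about $p_j$ has curvature at most $\varrho^{-2}$ and almost Euclidean volume.

Choose $\abs t\ll\varrho^2$ and fix such a $j$. Perelman's pseudolocality theorem~\cite[Theorem~10.3]{Per02} bounds the curvature on a neighborhood of $p_j$ up to the singular time. The volume of this neighborhood stays bounded away from zero, contrary to the hypothesis. So no nearby limit is a wide cylinder, and Theorem~\ref{thmfour} applies.
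\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfinite}]
Let $N_i$ be a sequence of such shrinkers, normalized and pointed at minima of their potentials. The entropy bound gives uniform noncollapsing at bounded scales~\cite{CN09}. Since $\RRR\ge1/C_0$, their flows are noncollapsed at all scales. The potentials satisfy~\eqref{fbounds} uniformly, by~\cite{HM11} and the soliton equation, and~\eqref{poinc} is the Bakry--\'Emery inequality. So the rescaled flows are uniformly controlled, and their entropy functions are constant. A subsequence converges to a shrinker $N$.

Every pointed limit of these flows has $\RRR\ge1/C_0$ for all $s$. Along the rescaled flow of a wide cylinder, however, $\RRR$ tends to zero. Hence $N$ has round ends by Lemma~\ref{lemends}, and both assumptions of Proposition~\ref{propconv} hold. For large $i$, the entropy of $N_i$ therefore equals that of $N$. All time slices of the flow of $N_i$ are isometric as pointed manifolds, so $N_i$ is isometric to $N$ with the limit metric of the proposition. In particular, $N_i$ is diffeomorphic to $N$.

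Thus every sequence has a subsequence with constant entropy and diffeomorphism type, which proves finiteness. If the $N_i$ were compact with diameters tending to infinity, then $N$ would be noncompact, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ache12}
A.~Ache.
On the uniqueness of asymptotic limits of the Ricci flow.
Preprint 2012, {\em arXiv:1211.3387}.

\bibitem{BCCD24}
R.~Bamler, C.~Cifarelli, R.~Conlon and A.~Deruelle.
A new complete two--dimensional shrinking gradient K\"ahler--Ricci soliton.
{\em Geom. Funct. Anal.}, 34:377--392, 2024.

\bibitem{BK22}
R.~Bamler and B.~Kleiner.
Uniqueness and stability of Ricci flow through singularities.
{\em Acta Math.}, 228:1--215, 2022.

\bibitem{BL26}
R.~Bamler and Y.~Lai.
Cylindrical Ricci flows and the PDE--ODI principle.
Preprint 2026, {\em arXiv:2611.29246}.

\bibitem{Bra69}
A.~Brandt.
Interior Schauder estimates for parabolic differential-- (or difference--) equations via the maximum principle.
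{\em Israel J. Math.}, 7:254--262, 1969.

\bibitem{Bre20}
S.~Brendle.
Ancient solutions to the Ricci flow in dimension 3.
{\em Acta Math.}, 225:1--102, 2020.

\bibitem{CN09}
J.~Carrillo and L.~Ni.
Sharp logarithmic Sobolev inequalities on gradient solitons and applications.
{\em Comm. Anal. Geom.}, 17:721--753, 2009.

\bibitem{CMZ24}
P.--Y.~Chan, Z.~Ma and Y.~Zhang.
On Ricci flows with closed and smooth tangent flows.
{\em Calc. Var. PDE}, 63, 2024.

\bibitem{CS21}
O.~Chodosh and F.~Schulze.
Uniqueness of asymptotically conical tangent flows.
{\em Duke Math. J.}, 170:3601--3657, 2021.

\bibitem{CCHZ26}
C.~Cifarelli, R.~Conlon, M.~Hallgren and J.~Zhang.
Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type~I.
Preprint 2026, {\em arXiv:2609.16733}.

\bibitem{CM25}
T.~H.~Colding and W.~P.~Minicozzi~II.
Singularities of Ricci flow and diffeomorphisms.
{\em Publ. Math. IH\'ES}, 2025.

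\bibitem{EMT11}
J.~Enders, R.~M\"uller and P.~Topping.
On Type~I singularities in Ricci flow.
{\em Comm. Anal. Geom.}, 19:905--922, 2011.

\bibitem{FL}
H.~Fang and Y.~Li.
Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow.
Preprint 2025.

\bibitem{Hal18}
M.~Hallgren.
The nonexistence of noncompact Type--I ancient 3--d $\kappa$--solutions of Ricci flow with positive curvature.
{\em arXiv:1801.08643}.

\bibitem{HM11}
R.~Haslhofer and R.~M\"uller.
A compactness theorem for complete Ricci shrinkers.
{\em Geom. Funct. Anal.}, 21:1091--1116, 2011.

\bibitem{HN14}
H.--J.~Hein and A.~Naber.
New logarithmic Sobolev inequalities and an $\eps$--regularity theorem for the Ricci flow.
{\em Comm. Pure Appl. Math.}, 67:1543--1561, 2014.

\bibitem{Li26}
Y.~Li.
Strong uniqueness of generalized cylindrical tangent flows.
Preprint 2026, {\em arXiv:2611.41106}.

\bibitem{LW24}
Y.~Li and B.~Wang.
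Rigidity of the round cylinders in Ricci shrinkers.
{\em J. Diff. Geom.}, 127:817--897, 2024.

\bibitem{LYZ26}
Y.~Li, L.~Yan and W.~Zhang.
On the geometry of asymptotically conical Ricci shrinkers (II): strong uniqueness.
Preprint 2026, {\em arXiv:2610.41345}.

\bibitem{Loj65}
S.~{\L}ojasiewicz.
Ensembles semi--analytiques.
IH\'ES notes, 1965.

\bibitem{MM15}
C.~Mantegazza and R.~M\"uller.
Perelman's entropy functional at Type~I singularities of the Ricci flow.
{\em J. Reine Angew. Math.}, 703:173--199, 2015.

\bibitem{Mey92}
Y.~Meyer.
Wavelets and operators.
Cambridge University Press, 1992.

\bibitem{Nab10}
A.~Naber.
Noncompact shrinking four solitons with nonnegative curvature.
{\em J. Reine Angew. Math.}, 645:125--153, 2010.

\bibitem{Ni06}
L.~Ni.
A note on Perelman's LYH--type inequality.
{\em Comm. Anal. Geom.}, 14:883--905, 2006.

\bibitem{Ni10}
L.~Ni.
Closed type~I ancient solutions to Ricci flow.
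In {\em Recent advances in geometric analysis}, Adv. Lect. Math. 11, 147--150, 2010.

\bibitem{OAI26}
OpenAI.
Uniqueness of tangent flows at the first singular time of embedded surface mean--curvature flow.
Preprint 2026, {\em github.com/openai/math}.

\bibitem{Per02}
G.~Perelman.
The entropy formula for the Ricci flow and its geometric applications.
Preprint 2002, {\em arXiv:math/0211159}.

\bibitem{Shi89}
W.--X.~Shi.
Deforming the metric on complete Riemannian manifolds.
{\em J. Diff. Geom.}, 30:223--301, 1989.

\bibitem{Sim83}
L.~Simon.
Asymptotics for a class of non--linear evolution equations, with applications to geometric problems.
{\em Ann. of Math.}, 118:525--571, 1983.

\bibitem{SW15}
S.~Sun and Y.~Wang.
On the K\"ahler--Ricci flow near a K\"ahler--Einstein metric.
{\em J. Reine Angew. Math.}, 699:143--158, 2015.

\bibitem{XZ26}
T.~Xu and Z.~Zhang.
Collapsed finite time singularities of the K\"ahler--Ricci flow on complex surfaces are of Type~I.
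Preprint 2026, {\em arXiv:2609.18834}.

\bibitem{Zha17}
Y.~Zhang.
On three--dimensional Type~I $\kappa$--solutions to the Ricci flow.
{\em arXiv:1708.02341}.

\end{thebibliography}
\end{document}
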